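\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\capa}{cap}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Extremality of Higher Bifurcation Currents]{On The Extremality of Higher Bifurcation Currents of Rational Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in an algebraic family of rational maps with $N$ moduli, the wedge product of the activity currents of any $k<N$ critical points is an extremal closed positive current. In particular, whenever algebraic cycles equidistribute to such a current, almost all of their irreducible components equidistribute individually.
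\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec_intro}

An \emph{algebraic family} of rational maps of degree $d\geq2$ is a morphism $\lambda\mapsto f_\lambda$ from a smooth irreducible quasi-projective variety $V$ to the space of such maps. It has \emph{maximal variation} if the induced map from $V$ to the moduli space $\cM_d$ is generically finite. The cubic polynomials $z^3-3c^2z+2c^3+v$ form such a family over $\C^2$. More generally, every irreducible subvariety of $\cM_d$, including $\cM_d$ itself, is dominated by a family of maximal variation whose critical points are \emph{marked}; i.e. given by morphisms $c_i:V\to\bP^1$.

Following DeMarco \cite{DeM}, one attaches to $c_i$ its \emph{activity current} $T_i$. It is the limit of $d^{-n}$ times the pullback of the Fubini--Study form by $\lambda\mapsto f_\lambda^{\circ n}(c_i(\lambda))$, and its support is the set where these maps fail to be a normal family. The \emph{higher bifurcation currents}
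$$\Theta=T_1\wedge\dots\wedge T_k$$
were introduced by Bassanelli and Berteloot \cite{BB} and by Dujardin and Favre \cite{DF}. For the full family of polynomials or of rational maps, the product of top degree is a multiple of the bifurcation measure $\mu_{\mathrm{bif}}$, whose support is the closure of the Misiurewicz parameters \cite{DF,BE}. These products cannot be read off from the activity loci. Douady observed that $\Supp(T_1\wedge T_2)$ is smaller than $\Supp T_1\cap\Supp T_2$ for cubic polynomials \cite[Example 6.13]{DF}, and Inou and Mukherjee \cite{IM} showed that the difference even contains parabolic-repelling parameters.

The usual way to study bifurcation currents is to approximate them by varieties defined by dynamical relations; see \cite{DF,Ok,GOV}, and \cite{YZ} for an arithmetic approach. These equidistribution theorems concern the union of all irreducible components of such a variety, or a whole Galois orbit. Irreducibility has been proved in some cases, for instance for cubic polynomials with a periodic critical point \cite{AK}. In general, however, equidistribution leaves open whether different components settle on different parts of parameter space, in which case the limit current would split into closed pieces.

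Our goal is to show that no such splitting exists, in any degree and any codimension. Recall that a closed positive current $\Theta$ is \emph{extremal} if every closed current $R$ with $0\leq R\leq\Theta$ is a multiple of $\Theta$. For the current of integration on a variety, this means that the variety is irreducible.

\begin{theorem}[Higher Bifurcation Currents Are Extremal]\label{main_thm}
Consider an algebraic family of rational maps of maximal variation over a variety $V$, with marked critical points $c_1,\dots,c_k$. If $1\leq k<\dim V$, then $\Theta=T_1\wedge\dots\wedge T_k$ is extremal. In particular, its support is connected.
\end{theorem}

\begin{theorem}[Equidistribution of Individual Components]\label{equi_thm}
Let $\Theta\neq0$ be as in Theorem~\ref{main_thm}, and let $Z_n$ be effective algebraic cycles such that $a_n[Z_n]\to\Theta$ for some $a_n>0$. Then $Z_n$ is a sum of effective cycles $Z_n'$ and $Z_n''$ such that $a_n[Z_n'']\to0$, and such that for \emph{every} choice of irreducible components $Y_n$ of $Z_n'$, there are $b_n>0$ with $b_n[Y_n]\to\Theta$.
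\end{theorem}

By Okuyama's theorem \cite{Ok}, applied $k$ times, Theorem~\ref{equi_thm} covers the codimension $k$ cycles cut out by the relations $f^{\circ n_i}(c_i)=c_i$ when the periods grow at sufficiently different speeds. In the full family of rational maps with $k=2d-3$, the components $Y_n$ are curves with one free critical point. After normalization, the bifurcation measures of these single irreducible curves converge to $\mu_{\mathrm{bif}}$.

Extremality is known for Green currents of H\'enon type maps (see \cite{DS}), where the proof uses the dynamics acting on currents. There is no such action on parameter space. Among structural results on bifurcation currents, the closest to ours are Dujardin's laminarity theorem for cubic polynomials \cite{Du}, and the cancellation theorem of Bianchi and He \cite{BH}. The latter decides when two products differing in one factor are proportional, whereas Theorem~\ref{main_thm} compares $\Theta$ with an arbitrary closed current below it. The main difficulty lies in the case $k\geq2$ for rational maps. There, $R$ has no scalar potential, and no escape locus is available to simplify the dynamics.

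The paper is organized as follows. In Section~\ref{sec_potentials}, we introduce a class $\cP$ of functions that are plurisubharmonic with respect to $L=T_1+\dots+T_k$ and grow slowly at infinity. They are constant on every irreducible variety on which $c_1,\dots,c_k$ are preperiodic.

Section~\ref{sec_MA} turns a closed current below $\Theta$ into a function in $\cP$. We solve a Monge--Amp\`ere equation in a collapsing K\"ahler class, and observe that Popovici's argument for the Morse inequality \cite{Po} is asymptotically sharp in this situation. If $\Theta$ is not extremal, the resulting function is not constant, and it is continuous on slices.

In Section~\ref{sec_one}, we treat one critical point by zooming in on a hypersurface where this point lands on a repelling cycle. The final Section~\ref{sec_proof} uses this case to approximate $\Theta$ by irreducible varieties on which $c_1,\dots,c_k$ are periodic. The function from Section~\ref{sec_MA} is constant on each of them, which gives a contradiction.

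\section{The Current $L$ and Its Potentials}\label{sec_potentials}

We fix a family as in Theorem~\ref{main_thm} with $\Theta\neq0$, and set $N=\dim V$ and $l=N-k\geq1$. We normalize $dd^c\log|z|=\delta_0$, and abbreviate plurisubharmonic to psh. The Bedford--Taylor calculus \cite{BT,GZ} is used freely. The currents $T_i$ have locally H\"older continuous potentials, and $T_i\wedge T_i=0$ (see for instance \cite[\S2.1]{BH}). Hence
$$L^k=k!\,\Theta,\qquad L^{k+1}=0.$$

Since $\Theta$ does not charge proper subvarieties, it suffices to prove extremality on a Zariski open subset. As $N\geq2$, we may therefore assume the following.
\begin{enumerate}
\item $V$ is a closed subvariety of an affine space. The map $V\to\cM_d$ has finite fibers, and no $f_\lambda$ is a flexible Latt\`es map.
\item Either no $f_\lambda$ has an exceptional point, or each has exactly one, which depends holomorphically on $\lambda$. We call the latter the \emph{polynomial case}.
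\item There are non-degenerate homogeneous lifts $\tilde f_\lambda:\C^2\to\C^2$, and lifts $\tilde c_i(\lambda)\in\C^2\setminus\{0\}$, with regular coefficients.
\end{enumerate}

Put $\rho=1+\frac12\log(1+\|\lambda\|^2)$ and $\omega=dd^c\rho$. Let $g_\lambda=\lim d^{-n}\log\|\tilde f_\lambda^{\circ n}\|$, and
$$G_n(\lambda)=\sum_{i=1}^k d^{-n}\log\|\tilde f_\lambda^{\circ n}(\tilde c_i(\lambda))\|,\qquad G(\lambda)=\sum_{i=1}^k g_\lambda(\tilde c_i(\lambda)).$$
Then $L=dd^cG$. By the Nullstellensatz, $\log\|\tilde f_\lambda(x)\|-d\log\|x\|$ and $\log\|\tilde c_i\|$ are $O(\rho)$. So there is an integer $C_0>0$ with
\begin{equation}\label{growth}
|G|\leq C_0\rho,\qquad |G-G_n|\leq C_0d^{-n}\rho.
\end{equation}
Estimates of this kind were used to control masses at infinity in \cite{GV}. We write $w\leq o(\rho)$ if $w-\delta\rho$ is bounded above for every $\delta>0$.

\begin{lemma}[Comparison of Masses]\label{mass}
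Let $S$ be a closed positive current of bidimension $(1,1)$ with $\int S\wedge\omega<\infty$. If $U,U'$ are locally bounded psh functions with $U-U'\leq o(\rho)$, then $\int S\wedge dd^cU\leq\int S\wedge dd^cU'$.
\end{lemma}
\begin{proof}
Let $\delta>0$. For $b$ large, $\max(U+b,U'+\delta\rho)$ equals $U+b$ on a given bounded open set. It equals $U'+\delta\rho$ outside a compact set. By Stokes' theorem, $\int S\wedge dd^cU\leq\int S\wedge(dd^cU'+\delta\omega)$.
\end{proof}

We apply this one factor at a time to products of currents whose potentials are $O(\rho)$. Such a product has finite mass, and its mass changes by $O(\delta)$ when the potentials change by at most $\delta\rho$ plus a constant.

Let $\cP$ be the set of functions $u:V\to\R$ such that
$$G+u\ \text{is psh},\qquad u\ \text{is bounded below},\qquad u\leq o(\rho).$$
Its elements are upper semicontinuous. It is stable under composition with convex non-decreasing functions of slope at most $1$.

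\begin{lemma}\label{constant}
Every $u\in\cP$ is constant on each irreducible subvariety of $V$ on which $c_1,\dots,c_k$ are persistently preperiodic.
\end{lemma}
\begin{proof}
It suffices to treat the normalization of an irreducible curve. On it, we have $\tilde f^{\circ n}(\tilde c_i)=\xi\,\tilde f^{\circ n'}(\tilde c_i)$ with $n\neq n'$ and $\xi$ holomorphic and nowhere zero. So $(d^n-d^{n'})g(\tilde c_i)=\log|\xi|$, and $G$ is harmonic. Thus $u$ is subharmonic. As $u\leq o(\rho)$, it extends subharmonically across the punctures, and is constant.
\end{proof}

We need the following theorem of Dinh, Nguy\^en and Sibony \cite[Theorem 1.1]{DNS}. The trace measure $\sigma$ of a product of currents with H\"older potentials is \emph{locally moderate}. This means that for a compact family of psh functions $U$ and a compact set $K$, the integrals $\int_Ke^{-aU}d\sigma$ are uniformly bounded for some $a>0$. We record a standard consequence for $\sigma=L^k\wedge\omega^l$.

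\begin{lemma}\label{L1}
If psh functions $U_j$ converge to a psh function $U$ in $L^1_\loc$ on an open subset of $V$, then they converge in $L^1_\loc(\sigma)$. In a chart, if $r_j\to0$, the same holds for the translates $U_j(\cdot+y)$, uniformly in $|y|\leq r_j$.
\end{lemma}
\begin{proof}
The sequence is bounded in $L^2_\loc(\sigma)$. Let $w$ be a weak limit of a subsequence. Suitable convex combinations of its tails converge to $w$ almost everywhere for $\sigma$. They also converge to $U$ in $L^1_\loc$, so their upper limit is $U$ outside a pluripolar set. Hence $w=U$. The same applies to $\max(U_j,U)$, and $|U_j-U|=2\max(U_j,U)-U_j-U$. For the last assertion, apply this to $U_j(\cdot+y_j)$ for arbitrary $y_j\to0$.
\end{proof}

\section{A Degenerate Monge--Amp\`ere Equation}\label{sec_MA}

In this section, $\eta=dd^c\rho_\eta$ denotes either $\omega$, with $\rho_\eta=\rho$, or the form $\eta_\pi$ with potential $\rho_\eta=\frac12\sum_{j=1}^l\log(1+|\pi_j|^2)$, where $\pi=(\pi_1,\dots,\pi_l):V\to\C^l$ is a linear map. We put
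$$\nu=L^k\wedge\eta^l,\qquad M=\nu(V),\qquad \MA(u)=(L+dd^cu)^k\wedge\eta^l.$$
By Lemma~\ref{mass}, $\MA(u)$ has total mass $M$ for all $u\in\cP$. We also set $F(t)=\log(1+e^t)$. Its derivative $F'$ increases from $0$ to $1$.

The next lemma is a variant of the pointwise inequalities in \cite{Po,LX}. Forms of top degree are regarded as numbers by means of a volume form.

\begin{lemma}\label{pointwise}
If $\beta$ is a positive definite $(1,1)$-form and $Q$ is a positive $(k,k)$-form, then
$$\beta^N\cdot(Q\wedge\eta^l)^l\leq\binom Nk(\beta^k\wedge\eta^l)\cdot(Q\wedge\beta\wedge\eta^{l-1})^l.$$
\end{lemma}
\begin{proof}
By continuity, we may assume that $\eta$ is positive definite. Let $b_1\leq\dots\leq b_N$ be the eigenvalues of $\beta$ with respect to $\eta$. Then $\beta^N=b_1\cdots b_N\,\eta^N$ and $\binom Nk\beta^k\wedge\eta^l\geq b_{l+1}\cdots b_N\,\eta^N$. In a diagonalizing basis, the form $\beta\wedge\eta^{l-1}-\frac1l(b_1+\dots+b_l)\eta^l$ is diagonal with non-negative coefficients. Hence $Q\wedge\beta\wedge\eta^{l-1}\geq(b_1\cdots b_l)^{1/l}\,Q\wedge\eta^l$.
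\end{proof}

\begin{proposition}\label{solve}
Let $Q$ be a closed current with $0\leq Q\leq AL^k$ for a constant $A$. Suppose that $0<M<\int Q\wedge\eta^l$. Then there is $u\in\cP$ such that
$$\MA(u)=F'(u)\,Q\wedge\eta^l.$$
\end{proposition}
\begin{proof}
Note that $Q\wedge L=0$, since $L^{k+1}=0$.

\smallskip
\emph{Step 1: an approximate equation.} Let $\epsilon>0$ be small, and take $n$ with $C_0d^{-n}\leq\epsilon^{l+1}$. Blowing up the projective closure of $V$ away from $V$, we obtain a smooth projective variety $X$ on which the maps $f^{\circ n}(c_i)$ and $\pi_j$ extend as morphisms to $\bP^1$. So $dd^cG_n$, $\omega$ and $\eta$ extend to smooth semipositive forms on $X$. There is an ample divisor supported on $X\setminus V$. Hence $X$ has a K\"ahler form equal to $dd^c\rho_X$ on $V$ with $\rho_X=O(\rho)$. We scale it so that $|\rho_X|\leq\epsilon^{l+1}\rho$. Set
$$\Gamma=G_n+\rho_X+\epsilon\rho_\eta,\qquad\theta=dd^c\Gamma.$$
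Then $\theta$ is a K\"ahler form on $X$, and $\theta\geq\epsilon\eta$. Comparing $\theta$ with $L+\epsilon\eta$ by Lemma~\ref{mass}, we get
\begin{equation}\label{classes}
\begin{gathered}
\int\theta^N=\binom Nk\epsilon^l\,(M+O(\epsilon)),\qquad\int\theta^k\wedge\eta^l=M+O(\epsilon),\\
\int Q\wedge(\theta-\epsilon\eta)\wedge\eta^{l-1}=O(\epsilon^2).
\end{gathered}
\end{equation}

Fix, independently of $\epsilon$, a locally finite partition of unity $(\chi_a)$ on $V$ with compact supports in charts. Let $\chi$ be a finite partial sum, increasing to $1$ as $\epsilon\to0$, with $\int(1-\chi)Q\wedge\eta^l\leq\epsilon$. Let $Q^{a,r}$ be the convolution of $Q$, in the $a$-th chart, with a smoothing kernel of radius $r\leq\epsilon$. Let $Q_r$ be the corresponding partial sum of the forms $\chi_aQ^{a,r}$. It is smooth and positive on $X$.

We use Yau's theorem in the following form \cite[Theorem 4]{Y}. Let $\Omega(x,t)$ be a smooth positive volume form on $X$, non-decreasing in $t\in\R$, with $\int\Omega(x,t_0)=\int\theta^N$ for some $t_0$. Then $(\theta+dd^c\phi)^N=\Omega(x,\phi)$ has a smooth solution with $\theta+dd^c\phi>0$. For small $\epsilon$ and $r$, our hypothesis on $M$ therefore yields a K\"ahler form $\beta=\theta+dd^c\phi$ with
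\begin{equation}\label{yau}
\beta^N=\binom Nk\epsilon^l\,F'(\phi)\,(Q_r\wedge\eta^l+r\theta^N).
\end{equation}
By \eqref{classes} and \eqref{yau}, both measures
$$\alpha=\beta^k\wedge\eta^l\qquad\text{and}\qquad\alpha'=F'(\phi)\,Q_r\wedge\eta^l$$
have total mass $M+O(\epsilon)$.

\smallskip
\emph{Step 2: if $r=r(\epsilon)$ is small enough, then}
\begin{equation}\label{key}
\int F'(\phi)\,Q_r\wedge\beta\wedge\eta^{l-1}\leq\epsilon\,(M+O(\epsilon)).
\end{equation}
The form $\beta'=F'(\phi)\theta+dd^cF(\phi)$ satisfies $\beta'\geq F'(\phi)\beta\geq0$, as $F$ is convex. Put
$$I(S)=\int F'(\phi)\,S\wedge\eta^l,\qquad J(S)=\int S\wedge\beta'\wedge\eta^{l-1}.$$
Lemma~\ref{mass}, applied in both directions to $\Gamma$ and $\Gamma+F(\phi)$, shows that $dd^cF(\phi)$ does not contribute to $J(Q)$. Using \eqref{classes}, we obtain
$$J(\chi Q)\leq J(Q)\leq\epsilon I(Q)+O(\epsilon^2)\leq\epsilon I(\chi Q)+O(\epsilon^2).$$
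The left side of \eqref{key} is at most $J(Q_r)$, and $I(Q_r)=M+O(\epsilon)$. So it suffices to show that, for fixed $\epsilon$, the differences $I(Q_r)-I(\chi Q)$ and $J(Q_r)-J(\chi Q)$ tend to $0$ with $r$, uniformly over all smooth $\theta$-psh functions $\phi$.

Since $Q^{a,r}-Q$ is closed, we can move $dd^c$ from $F(\phi)$ to $\chi_a$. Each difference becomes a finite sum of terms $\int w\,\Xi\wedge(Q^{a,r}-Q)$. Here $\Xi$ is a fixed test form, and $w$ is $F'(\phi)$ or $F(\phi)-F(\sup\phi)$. Moving the convolution to $w\,\Xi$, we bound such a term by a constant times
$$\sup_{|y|\leq r}\int_K|\phi(\cdot+y)-\phi|\,d\sigma+r\int_K(1+|\phi-\sup\phi|)\,d\sigma$$
for a fixed compact set $K$. The functions $\phi-\sup\phi$ lie in a compact family. By Lemma~\ref{L1}, this bound tends to $0$ uniformly, which proves \eqref{key}. We also take $r$ so small that the masses of $Q_r\wedge\eta^l$ and $\chi Q\wedge\eta^l$ differ by at most $\epsilon$.

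\smallskip
\emph{Step 3: $\alpha-\alpha'\to0$ in total variation as $\epsilon\to0$.} On the set where $\alpha'>0$, define
$$q=\frac{\alpha}{\alpha'},\qquad p=\frac{Q_r\wedge\beta\wedge\eta^{l-1}}{\epsilon\,Q_r\wedge\eta^l}.$$
Lemma~\ref{pointwise} and \eqref{yau} give $qp^l\geq1$. By Step 1 and \eqref{key}, the integrals of $q$ and $p$ against $\alpha'$ are at most $M+O(\epsilon)$. Hence
$$\int\bigl(q+lq^{-1/l}-l-1\bigr)\,\alpha'\leq O(\epsilon).$$
The integrand is a non-negative convex function of $q$ that vanishes only at $q=1$. So $\int(1-q)_+\,\alpha'\to0$. The claim follows, as the masses of $\alpha$ and $\alpha'$ have the same limit.

\smallskip
\emph{Step 4: the limit function.} We now index our objects by $\epsilon$. The functions $U_\epsilon=\Gamma_\epsilon+\phi_\epsilon$ are psh, and $|\Gamma_\epsilon-G|=O(\epsilon)\rho$. Fix any $m$. For small $\epsilon$, the function $U_\epsilon-G_m-2C_0d^{-m}\rho$ is bounded above. It therefore extends to a quasi-psh function on a compactification depending only on $m$, with a lower bound on its $dd^c$ depending only on $m$. Such functions form a compact family modulo constants. So along a sequence $\epsilon\to0$, there are constants $b_\epsilon\to b\in[-\infty,\infty]$ such that $\phi_\epsilon-b_\epsilon\to u_0$ in $L^1_\loc$, with $G+u_0$ psh. The same compactness shows that $u_0-3C_0d^{-m}\rho$ is bounded above for every $m$. Thus $u_0\leq o(\rho)$.

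The measures $Q_r\wedge\eta^l$ converge to $Q\wedge\eta^l$ without loss of mass. Moving the convolution onto the integrand as in Step 2, and using Lemma~\ref{L1}, we see that $\alpha'_\epsilon\to F'(u_0+b)\,Q\wedge\eta^l$, again without loss of mass. The limit has mass $M$, and $0<M<\int Q\wedge\eta^l$. So $b$ is finite, and we put $u=u_0+b$. In the same way, we obtain two further facts. First, if $\delta_\epsilon\to0$ slowly enough, then
\begin{equation}\label{slow}
\alpha'_\epsilon\bigl(\{U_\epsilon\leq G+u-\delta_\epsilon\}\bigr)\to0.
\end{equation}
Second, $h(u)\alpha'_\epsilon\to h(u)F'(u)\,Q\wedge\eta^l$ for every bounded Lipschitz function $h$.

\smallskip
\emph{Step 5: the limit equation.} For $s>0$, let $u_s=\max(u,-s)\in\cP$ and $W_\epsilon=\max(U_\epsilon,G+u_s-\delta_\epsilon)$. The functions $W_\epsilon$ tend to $G+u_s$ in $L^1_\loc$, and are at least $G+u_s-\delta_\epsilon$. So they converge in capacity, and
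$$(dd^cW_\epsilon)^k\wedge\eta^l\to\MA(u_s).$$
The left side equals $\alpha_\epsilon$ on the open set $\{U_\epsilon>G+u_s-\delta_\epsilon\}$. Let $h$ be Lipschitz with $0\leq h\leq\mathbf 1_{(-s,\infty)}$. By Step 3 and \eqref{slow}, the left side is at least $h(u)\alpha'_\epsilon$, up to a measure whose mass tends to $0$. Therefore
\begin{equation}\label{limit}
\MA(u_s)\geq\mathbf 1_{\{u>-s\}}F'(u)\,Q\wedge\eta^l.
\end{equation}
Moreover, $\MA(u_s)=\nu$ on the open set $\{u<-s\}$. Both $\MA(u_s)$ and $F'(u)Q\wedge\eta^l$ have mass $M$, so
$$\nu(\{u<-s\})\leq\int_{\{u\leq-s\}}F'(u)\,Q\wedge\eta^l\leq AF'(-s)\,\nu(\{u\leq-s\}).$$
Choose $s$ with $AF'(-s)<1$ and $\nu(\{u=-s\})=0$. Then $u>-s$ almost everywhere for $\nu$. Hence the two sides of \eqref{limit} have the same mass and are equal, and $u_s$ is the desired solution.
\end{proof}

\begin{lemma}[A Criterion for Extremality]\label{criterion}
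Suppose that $\Theta$ is not extremal. Then for some $\eta=\eta_\pi$ and some constant $A$, there is $u\in\cP$ with $\MA(u)\leq A\nu$ that is not constant $\nu$-almost everywhere.
\end{lemma}
\begin{proof}
We first note that if $u\in\cP$ equals a constant $\kappa$ almost everywhere for $\nu$, and $\MA(u)\leq A\nu$, then $\MA(u)=\nu$. Indeed, for $\delta>0$, locality of the Monge--Amp\`ere operator in the plurifine topology gives
$$\MA(\max(u,\kappa+\delta))\geq\nu,\qquad\MA(\max(u,\kappa-\delta))\geq\MA(u).$$
All four measures have mass $M$, so these are equalities. Now let $\delta\to0$.

Let $R\neq0$ be closed with $0\leq R\leq L^k$. Let $\pi_1,\dots,\pi_l$ range independently over the linear forms of norm one. For $S=R$ and $S=L^k$, Lemma~\ref{mass} gives $\int S\wedge\eta_\pi^l\leq l!\int S\wedge\omega^l$. The average of $\frac12\log(1+|\pi_j|^2)$ differs from $\rho$ by a bounded function. So equality holds on average, and hence for almost every $\pi$.

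For each such $\pi$, apply Proposition~\ref{solve} to a large multiple of $R$. If the conclusion of the lemma fails, then the solution is constant $\nu$-almost everywhere. By the first paragraph, $R\wedge\eta_\pi^l=c\,L^k\wedge\eta_\pi^l$, and $c=\int R\wedge\omega^l/\int L^k\wedge\omega^l$ does not depend on $\pi$. The forms $\eta_\pi^l$ span the $(l,l)$-forms at every point. Thus $R=cL^k$, and $\Theta$ is extremal.
\end{proof}

An upper semicontinuous function can be constant on a dense union of subvarieties without being constant almost everywhere. To make use of Lemma~\ref{constant}, we therefore need some continuity. For $t\in\C^l$, let $\Lambda_t=\pi^{-1}(t)$. For almost every $t$, it is empty or smooth of dimension $k$, and we set $\nu_t=(L|_{\Lambda_t})^k$. The measure $\nu$ is the integral of the $\nu_t$ against a smooth volume form on $\C^l$.

\begin{lemma}[Continuity on Slices]\label{continuity}
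Let $\eta=\eta_\pi$, and let $u\in\cP$ satisfy $\MA(u)\leq A\nu$. Then for almost every $t$, the restriction $u|_{\Lambda_t}$ is continuous at $\nu_t$-almost every point.
\end{lemma}
\begin{proof}
We may assume that $u\geq0$. By Fubini's theorem, $U=G+u$ satisfies $(dd^cU)^k\leq A\nu_t$ on $\Lambda_t$ for almost every $t$. Fix such a $t$, and a component $\Lambda$ of $\Lambda_t$ with $\nu_t(\Lambda)>0$. We work on $\Lambda$.

We first construct a barrier at infinity. On a smooth compactification of $\Lambda$ depending on $n$, the forms $dd^cG_n$ and $2C_0d^{-n}\omega$ define nef rational classes $a$ and $a'$. By Lemma~\ref{mass}, $a^k=\nu_t(\Lambda)+O(d^{-n})$ and $a^{k-1}\cdot a'=O(d^{-n})$. For large $n$ we get $a^k>k\,a^{k-1}\cdot a'$, so $a-a'$ is big by Siu's criterion \cite[Theorem 2.2.15]{La}. Let $\psi\leq0$ be a quasi-potential of an effective $\mathbb Q$-divisor in this class. Then $W=G_n-2C_0d^{-n}\rho+\psi$ is psh on $\Lambda$, and it is finite and continuous outside a hypersurface. By \eqref{growth},
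$$W\leq G-\delta\rho,\qquad\text{where}\quad\delta=C_0d^{-n}.$$

Let $x$ be a point outside this hypersurface, and let $0<\tau<1$. As $\Lambda$ is Stein, there are smooth psh functions $U_j$ decreasing to $U$ \cite{FN}. Put $W_j=(1-\tau)U_j+\tau W$. Since $u\leq o(\rho)$, we can choose $B>\rho(x)$ such that $u<\tau\delta\rho$ on the compact shell $\{B\leq\rho\leq B+1\}$. For large $j$, we then have $U_j<G+\tau\delta\rho$ on the shell, and so $W_j<G\leq U$ there. Hence for $s\geq0$, the sets
$$E_j(s)=\{\rho<B+1\}\cap\{U<W_j-s\}$$
lie in the compact set $K=\{\rho\leq B\}$.

We now run Ko{\l}odziej's iteration \cite{Ko}. Let $\capa$ be the Bedford--Taylor capacity relative to $\{\rho<B+1\}$. The comparison principle gives
\begin{equation}\label{cap}
s'^{\,k}\capa(E_j(s+s'))\leq\int_{E_j(s)}(dd^cU)^k\leq A\,\nu_t(E_j(s))\qquad(s'>0).
\end{equation}
Since $\nu_t$ is locally moderate, the usual volume-capacity argument gives $\nu_t(E)\leq C\capa(E)^2$ for Borel sets $E\subset K$ (see \cite{GZ}). Thus $e_j(s)=\nu_t(E_j(s))$ satisfies
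$$e_j(s+s')\leq C'\,s'^{\,-2k}\,e_j(s)^2,$$
with $C'$ independent of $j$. As $\lim W_j\leq U$, we have $e_j(\tau)\to0$. For $j$ large, iterating with $s'=\tau/2,\tau/4,\dots$ gives $e_j(2\tau)=0$. By \eqref{cap}, $E_j(3\tau)$ has zero capacity. So $U\geq W_j-3\tau$ almost everywhere, and hence everywhere, on $\{\rho<B+1\}$. It follows that
$$\liminf_{x'\to x}U(x')\geq(1-\tau)U(x)+\tau W(x)-3\tau.$$
Letting $\tau\to0$, we see that $U$ is continuous at $x$. Finally, $\nu_t$ does not charge hypersurfaces of $\Lambda$.
\end{proof}

\section{One Critical Point}\label{sec_one}

In this section $k=1$ and $N\geq2$. We write $c=c_1$ and $T=T_1=L$.

\begin{proposition}\label{one}
The current $T$ is extremal.
\end{proposition}

If $T$ were not extremal, it would have a local potential that is constant on the hypersurfaces where $c$ is preperiodic. We transfer this property to the dynamical plane by rescaling, as in Tan Lei's similarity theorem \cite{T}. There it forces the map to be a polynomial, in the spirit of Lopes' theorem \cite{Lo}. The polynomial case is excluded by a growth argument.

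\begin{lemma}\label{vanishing}
If $T$ is not extremal, then there are $v\in\cP$ and an open set $O$ meeting $\Supp T$ such that $T+dd^cv$ vanishes on $O$ and outside $\Supp T$.
\end{lemma}
\begin{proof}
For $w\in\cP$, the positive current $(T+dd^cw)\wedge T$ has the same mass as $T\wedge T=0$. So $dd^cw\wedge T=0$. Let $u$ be given by Lemma~\ref{criterion}. On a bounded interval, a smooth function $\psi$ is a linear combination of convex non-decreasing functions of slope at most $1$. Hence $dd^c\psi(u)\wedge T=0$. Applying this to $\psi$ and to $\psi^2$, we get $d\psi(u)\wedge d^c\psi(u)\wedge T=0$. By the Cauchy--Schwarz inequality, $\psi(u)T$ is closed.

Choose $b$ such that $T$ charges both the open set $O=\{u<b\}$ and the set $\{u>b\}$. Take $0\leq\psi\leq1$ positive exactly on $(b,\infty)$. Apply Proposition~\ref{solve} to a large multiple $Q$ of $\psi(u)T$, this time with $\eta=\omega$. The solution $v$ satisfies $(T+dd^cv)\wedge\omega^{N-1}\leq Q\wedge\omega^{N-1}$. So the positive current $T+dd^cv$ vanishes outside $\Supp Q$.
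\end{proof}

\begin{lemma}[Varying Rates]\label{rates}
Let $B\subset\C^{N-1}$ be a ball, let $h(s,t)$ be holomorphic on the product of $B$ with a disk about $0$, and let $D>1$. Let $t_j\to0$ and $w_j\to w$ be uniformly convergent sequences of holomorphic functions on $B$. Assume that $|t_j|^{1/j}\to r$, where $r:B\to(0,1)$ is the modulus of a non-constant holomorphic function. Suppose that for every large $j$,
$$\re\bigl(h(s,t_j(s))+D^{-j}w_j(s)\bigr)$$
is independent of $s$. Then $w$ is constant. If all $w_j$ vanish, then $h$ is constant.
\end{lemma}
\begin{proof}
The holomorphic function in parentheses is itself constant. Letting $j\to\infty$, we see that $h(s,0)$ is constant, say $0$. If $h\equiv0$, we are done. Otherwise $h=t^i(h_i(s)+O(t))$ with $i\geq1$ and $h_i\not\equiv0$. For a dense set of pairs $(s,s')$, we have
$$\bigl|h(s,t_j(s))-h(s',t_j(s'))\bigr|^{1/j}\longrightarrow\max(r(s),r(s'))^i\notin\{0,1/D\}.$$
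But the left side equals $D^{-1}|w_j(s)-w_j(s')|^{1/j}$. This tends to $1/D$ if $w(s)\neq w(s')$, and it is $0$ if $w_j$ vanishes.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{one}]
Suppose that $T$ is not extremal, and let $v$ and $O$ be as in Lemma~\ref{vanishing}.

\smallskip
\emph{Step 1: a hypersurface and its neighbors.} The critical point $c$ is active somewhere in $O$. By Montel's theorem, there is a local hypersurface $H\subset O$ on which $f_\lambda^{\circ m}(c(\lambda))$ equals a repelling periodic point $x(\lambda)$. Let $p$ be the period of $x$, let $\mu(\lambda)$ be its multiplier, and put $D=d^p$. Let $P_\lambda:\C\to\bP^1$ be a Poincar\'e function, depending holomorphically on $\lambda$. It is locally injective at $0$, and
$$P_\lambda(0)=x(\lambda),\qquad P_\lambda(\mu(\lambda)z)=f_\lambda^{\circ p}(P_\lambda(z)).$$
It omits only exceptional points, and its critical values lie on forward critical orbits. Near a generic point $\lambda_0\in H$, there are coordinates $\lambda=(s,t)\in\C^{N-1}\times\C$ and an integer $e\geq1$ such that
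$$H=\{t=0\},\qquad f_\lambda^{\circ m}(c(\lambda))=P_\lambda(t^e).$$

Let $y(\lambda)$ be holomorphic and nowhere zero near $\lambda_0$. We take $e$-th roots in the equation $t^e=\mu(s,t)^{-j}y(s,t)$ and apply Rouch\'e's theorem. For large $j$, this gives holomorphic solutions $t_j(s)$ on a small fixed ball, with
$$t_j\to0,\qquad|t_j(s)|^{1/j}\to|\mu(s,0)|^{-1/e}.$$
On the graph of $t_j$, we have $f_\lambda^{\circ(m+pj)}(c(\lambda))=P_\lambda(y(\lambda))$.

Call $q\in\bP^1$ \emph{good} if its orbit under $f_{\lambda_0}$ lands on a repelling cycle that is disjoint from the forward critical orbits. All but finitely many repelling cycles have this property. A good point continues holomorphically as a preperiodic point $q(\lambda)$. It has preimages under $P_{\lambda_0}$, all of which are non-zero and non-critical. So each of them continues to a function $y(\lambda)$ with $P_\lambda(y(\lambda))=q(\lambda)$. On each of the associated graphs, $c$ is preperiodic, and $v$ is constant by Lemma~\ref{constant}.

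\smallskip
\emph{Step 2: some good cycle has a non-constant multiplier along $H$.} The algebraic hypersurface containing $H$ has positive dimension, and the family over it is neither isotrivial nor Latt\`es. By McMullen's theorem \cite[Theorem 2.2]{McM}, such a family is not stable. So it contains maps with superattracting cycles of arbitrarily large period $n$. For large $n$, the map $f_{\lambda_0}$ has no parabolic cycle of formal period $n$, and all its cycles of period $n$ are repelling and good. If their multipliers were all constant along $H$, then the multiplier polynomial of period $n$ would be constant on the algebraic hypersurface. It would then never have the root $0$, which is a contradiction.

The multiplier of such a cycle remains non-constant along the associated graphs for large $j$. Replacing $H$ by one of these graphs, we may assume that \emph{$\mu$ itself is non-constant along $H$}. We choose the new generic point $\lambda_0$ so that $\mu(\lambda_0)^i\neq D$ for all $i\geq1$. Step 1 and the previous paragraph apply to the new pair $(H,\lambda_0)$.

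\smallskip
\emph{Step 3: the polynomial case.} Let $G^+\geq0$ be the escape rate of $c$. It is a continuous potential of $T$, and it is pluriharmonic on $\{G^+>0\}$. By Lemma~\ref{vanishing}, $v+G^+$ is pluriharmonic on $O\cup\{G^+>0\}$. It is constant on each graph associated with a good point, so it is constant near $\lambda_0$ by Lemma~\ref{rates}.

Every neighborhood of $\lambda_0$ meets $\{G^+>0\}$, as one sees by taking for $y$ a constant such that $P_{\lambda_0}(y)$ escapes. Hence $v+G^+$ is constant on some component $E$ of $\{G^+>0\}$. Since $v$ is bounded below, $\mathbf 1_EG^+$ is a bounded non-constant psh function on $V$. This is impossible.

\smallskip
\emph{Step 4: transfer to the dynamical plane.} From now on, there are no exceptional points. We lift $P_\lambda$ to a holomorphic map $\tilde P_\lambda:\C\to\C^2\setminus\{0\}$ with
$$\tilde P_\lambda(\mu(\lambda)z)=\tilde f_\lambda^{\circ p}(\tilde P_\lambda(z)).$$
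To do so, start with a local lift $S$ whose value at $0$ is fixed by $\tilde f^{\circ p}$. Then $\tilde f^{\circ p}(S(z))=\exp(\sum_{i\geq1}\kappa_iz^i)\,S(\mu z)$. We multiply $S$ by $\exp(\sum_{i\geq1}\kappa_iz^i/(\mu^i-D))$, and extend the result by the functional equation. The construction is holomorphic in $\lambda$ near $\lambda_0$.

The function $\gamma_\lambda=g_\lambda\circ\tilde P_\lambda$ satisfies $\gamma_\lambda(\mu z)=D\gamma_\lambda(z)$. Near $\lambda_0$, both $d^mG-\gamma_\lambda(t^e)$ and $G+v$ are pluriharmonic. So for some holomorphic function $h$,
$$-d^mv(s,t)=\gamma_\lambda(t^e)+\re h(s,t).$$
Let $y(\lambda)$ be associated with a good point. Since $q(\lambda)$ is preperiodic, $\gamma_\lambda(y(\lambda))$ is pluriharmonic, as in the proof of Lemma~\ref{constant}. On the graph of $t_j$, the function $v$ is constant and $\gamma_\lambda(t^e)=D^{-j}\gamma_\lambda(y(\lambda))$. Lemma~\ref{rates} now shows that
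\begin{equation}\label{frozen}
\lambda\mapsto\gamma_\lambda(y(\lambda))\ \text{is constant along $H$ near $\lambda_0$.}
\end{equation}

By Step 2, there is a good periodic point $x'$ whose multiplier $\mu'$ is non-constant along $H$. Let $q$ be an iterated preimage of $x'$, and let $z,z'\in P_{\lambda_0}^{-1}(q)$. We restrict to parameters $s\in H$. Near $q(s)$, we use the coordinate $\zeta$ obtained by pulling back a Koenigs coordinate at $x'(s)$. Let $z_s(\zeta)$ and $z'_s(\zeta)$ be the inverse branches of $P_s$ with values near $z$ and $z'$. For some holomorphic function $\tilde h$,
$$\tilde P_s(z'_s(\zeta))=\exp(\tilde h(s,\zeta))\,\tilde P_s(z_s(\zeta)),\qquad\re\tilde h=\gamma_s\circ z'_s-\gamma_s\circ z_s.$$
Let $y'(s)\neq0$ be the Koenigs coordinate of another good point near $x'$. The points with coordinates $\zeta_j(s)=\mu'(s)^{-j}y'(s)$ are continuations of good points. By \eqref{frozen} and analytic continuation, $\re\tilde h(s,\zeta_j(s))$ is independent of $s$ on a fixed ball. By Lemma~\ref{rates}, $\tilde h$ is constant.

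\smallskip
\emph{Step 5: a form with one pole.} We fix $\lambda=\lambda_0$ and drop it from the notation. The ratio $\tilde P(z')/\tilde P(z)$ is a scalar holomorphic function on the analytic curve
$$\mathcal C=\{(z,z')\in\C^2:P(z)=P(z')\}.$$
By Step 4, it is constant near each point lying over an iterated preimage of $x'$. Such points are smooth points of $\mathcal C$.

We claim that every irreducible component $\mathcal C_0$ contains one of them. It is neither horizontal nor vertical, so its first projection is open. The complement of this projection is polar. Indeed, by Hartogs' theorem, $z\mapsto-\log\inf\{|z'|:(z,z')\in\mathcal C_0\}$ is subharmonic outside a discrete set, and it is $-\infty$ exactly on that complement. The preimage under $P$ of the Julia set is not polar, so it meets the projection. The claim follows, since the iterated preimages of $x'$ are dense in the Julia set.

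Thus $\tilde P(z')/\tilde P(z)$ is constant on each irreducible component of $\mathcal C$. Write $\tilde P=(P_1,P_2)$, so that $P=P_1/P_2$. The form $dP_2/P_2$ has the same pullback under the two projections of $\mathcal C$. Since $P$ is onto, this form descends to a meromorphic $1$-form on $\bP^1$. The latter is holomorphic on $\C$. It has a simple pole at $\infty$, because $dP_2/P_2=dP_1/P_1-dP/P$. This contradicts the residue theorem.
\end{proof}

\section{Proof of Theorem~\ref{main_thm}}\label{sec_proof}

The next two statements concern arbitrary families of maximal variation, without the normalizations of Section~\ref{sec_potentials}.

\begin{lemma}\label{choquet}
The conclusion of Theorem~\ref{equi_thm} holds for every non-zero extremal current $\Theta$ on $V$.
\end{lemma}
\begin{proof}
Let $\|S\|$ be the integral of a positive continuous weight against the trace measure of $S$. If the weight decays fast enough and is suitably scaled, then $\|a_n[Z_n]\|\to\|\Theta\|=1$. The closed positive currents of the same bidegree as $\Theta$ with $\|S\|\leq1$ form a compact convex metrizable set, and $\Theta$ is an extreme point of it.

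The current $[Z_n]/\|[Z_n]\|$ is the barycenter of a probability measure carried by the points $[Y]/\|[Y]\|$, where $Y$ runs over the components of $Z_n$. Every limit of these measures has barycenter $\Theta$. It is therefore the Dirac mass at $\Theta$ \cite[Proposition 1.4]{Ph}. We let $Z_n'$ consist of the components with $[Y]/\|[Y]\|$ within distance $\delta_n$ of $\Theta$, where $\delta_n\to0$ slowly enough.
\end{proof}

\begin{proposition}\label{irreducible}
Let $0\leq k<\dim V$ and $\Theta=T_1\wedge\dots\wedge T_k\neq0$. Then there are irreducible subvarieties $Z_j$ of codimension $k$, on which $c_1,\dots,c_k$ are periodic, and $b_j>0$ such that $b_j[Z_j]\to\Theta$.
\end{proposition}
\begin{proof}
We use induction on $k$. For $k=0$, take $Z_j=V$. Let $k\geq1$. As $T_k\neq0$, the point $c_k$ is not persistently periodic. Okuyama's theorem \cite[Theorem 1]{Ok} states that in any holomorphic family over a connected manifold, the divisors $\{f^{\circ n}(c_k)=c_k\}$, divided by $d^n+1$, then converge to $T_k$. By Proposition~\ref{one} and Lemma~\ref{choquet}, there are irreducible hypersurfaces $H_j$, on which $c_k$ is periodic, such that $b_j[H_j]\to T_k$ for some $b_j>0$.

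Since $T_k$ does not charge hypersurfaces, no hypersurface occurs infinitely often in this sequence. So for large $j$, the family over a resolution of $H_j$ has maximal variation. As the potentials are continuous,
$$b_j\,T_1\wedge\dots\wedge T_{k-1}\wedge[H_j]\to\Theta.$$
For large $j$, the current on the left is non-zero, and it is the pushforward of the corresponding current on the resolution. The resolution has dimension $\dim V-1>k-1$. We apply the induction hypothesis to it, push forward, and pass to a diagonal sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main_thm}]
We return to the normalizations of Section~\ref{sec_potentials}, and suppose that $\Theta$ is not extremal. Let $\pi$ and $u$ be given by Lemma~\ref{criterion}. Let $Z_j$ be given by Proposition~\ref{irreducible}, with $b_j$ rescaled so that $S_j=b_j[Z_j]\to L^k$. By Lemma~\ref{constant}, $u$ equals a constant $\kappa_j$ on $Z_j$. Passing to a subsequence, we may assume that $\kappa_j\to\kappa\in(-\infty,\infty]$.

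Let $\xi\geq0$ be a test function on $V$. The current $\pi_*(\xi S_j)$ is a function on $\C^l$, whose value at almost every $t$ is $b_j\sum_{x\in Z_j\cap\Lambda_t}\xi(x)$. These functions converge as distributions to $t\mapsto\int\xi\,d\nu_t$. They are supported in a fixed compact set, and their differentials $\pi_*(d\xi\wedge S_j)$ have bounded mass. So they converge in $L^1$, and almost everywhere along a subsequence.

We do this for countably many $\xi$, chosen so that the sets $\{\xi>0\}$ form a basis of the topology of $V$. Along a diagonal subsequence, we find that for almost every $t$, each point of $\Supp\nu_t$ is a limit of points $x_j\in Z_j\cap\Lambda_t$. Since $u(x_j)=\kappa_j$, Lemma~\ref{continuity} shows that $u=\kappa$ almost everywhere for $\nu_t$, for almost every $t$. Thus $u$ is constant $\nu$-almost everywhere, contrary to its choice.

Hence $\Theta$ is extremal. Its restriction to an open and closed subset of its support is a closed current, so the support is connected.
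\end{proof}

Theorem~\ref{equi_thm} follows from Theorem~\ref{main_thm} and Lemma~\ref{choquet}.

\begin{remark}
\begin{enumerate}
\item Neither hypothesis of Theorem~\ref{main_thm} can be dropped. If $k=\dim V$, then a non-zero $\Theta$ is a measure without atoms, and so it is not extremal. Pulling such a family back to $V\times\C$ gives a non-extremal current of positive dimension in a family that does not have maximal variation.

\item Theorem~\ref{equi_thm} does not assert that every Zariski generic sequence of components equidistributes. A limit of components from $Z_n''$ need not be dominated by a multiple of $\Theta$, and Proposition~\ref{solve} relies on this domination.

\item For $\cM_d$, our theorem covers every product of activity currents except $\mu_{\mathrm{bif}}$ itself. It does not decide whether $\Supp(\mu_{\mathrm{bif}})$ is connected in $\cM_d$.
\end{enumerate}
\end{remark}

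\end{document}
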